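\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{note}[thm]{Notation}

\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\db}{\ov{\partial}}

\begin{document}

\title[A birational Torelli theorem]{Degeneration of moduli of bundles, heights and a birational Torelli theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14C34, 14H60, 14G40, Secondary 14D07, 32G15, 32G34}

\keywords{Torelli theorem, moduli of vector bundles, N\'eron--Tate height, small points, isomonodromy, symmetric tensors}


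\begin{abstract}
A curve is determined by its moduli space of stable bundles with fixed determinant of degree prime to the rank. This space is rational, so its function field knows nothing about the curve. We prove that for a non-isotrivial curve over a complex function field, the function field of the moduli space together with its canonical height does determine the curve. More generally, a subvariety of a product of such moduli spaces which dominates every factor and has dense small points is a product of graphs of isomorphisms. Thus, unlike Jacobians, these spaces admit neither isogenies nor addition laws. The rank, the genus and the degenerations of the curves are arbitrary.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\mb{C}$ and over an algebraic closure $\ov{K}$ of the function field $K$ of a smooth complex curve $B$. Let $X$ be a smooth projective curve of genus at least $2$, let $r \ge 2$, and let $\Lambda$ be a line bundle on $X$ of degree prime to $r$. By a \emph{moduli space of bundles on} $X$ we always mean the moduli space $M=M_X(r,\Lambda)$ of stable bundles of rank $r$ and determinant $\Lambda$. It is a Fano manifold of Picard number one.

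Mumford and Newstead \cite{MN} showed for $r=2$ that $M$ determines $X$, by identifying the second intermediate Jacobian of $M$ with the Jacobian of $X$. Narasimhan and Ramanan \cite{NR} and Tyurin \cite{Ty} treated every rank. Basu, Dan and Kaur \cite{BDK} followed the isomorphism of Mumford and Newstead through a degeneration. They extended it to N\'eron models and deduced a Torelli theorem for one-nodal curves. Recent variants include \cite{BDP, GGL}.

These theorems all start from an \emph{isomorphism} of moduli spaces. A birational map gives no information, because $M$ is rational \cite{KS}. In this article we show that the situation changes once the curve moves in a family. The additional structure is the analogue for $M$ of the N\'eron--Tate height.

Suppose that $X$ is defined over $K$, and spread $M$ out to a family $\mc{M} \to B$. By the Narasimhan--Seshadri theorem the fibers are locally identified with one space of flat connections. Hence $\mc{M}$ carries a foliation, called the \emph{isomonodromy foliation}. The symplectic form of the fibers extends to a semi-positive $(1,1)$-form $\omega$ which vanishes along the leaves. A point $P \in M(\ov{K})$ is a section of $\mc{M}$ over a finite cover $B' \to B$, and its \emph{canonical height} is
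\begin{equation}\label{height}
\hh(P):=\frac{1}{\deg(B'/B)}\int_{B'}P^*\omega .
\end{equation}
On an abelian scheme the same formula gives the N\'eron--Tate height (see \cite{CGHX}). In the case of good reduction, $\hh(P)$ is the normalized Bogomolov discriminant of the bundle $P$ on the fibered surface (Proposition \ref{finite}). We prove:

\begin{thm}[See Corollary \ref{torelli}]\label{intro1}
Let $M$ and $M'$ be moduli spaces of bundles on non-isotrivial curves $X$ and $X'$ over $\ov{K}$. Let $\phi:M \dashrightarrow M'$ be a dominant rational map. Suppose that for some constant $c$ we have $\hh(\phi(P)) \le c\,\hh(P)$ for all $P$ in a dense open subset of $M$. Then $\phi$ is an isomorphism. In particular, $X \cong X'$.
\end{thm}

This is a special case of a classification of the algebraic relations among small points. On a product $M_1 \times \dots \times M_n$, let $\hh$ be the sum of the heights of the coordinates. A subvariety $Z$ has \emph{dense small points} if for every $\epsilon>0$ the set $\{P \in Z(\ov{K}) : \hh(P)<\epsilon\}$ is Zariski dense in $Z$. The moduli spaces themselves have this property (Proposition \ref{dense}). We call $Z$ \emph{diagonal} if there is a set $I \subset \{1,\dots,n\}$, and for each $j \notin I$ an index $i(j) \in I$ and an isomorphism $\phi_j:M_{i(j)} \to M_j$, such that
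\[Z=\{(x_1,\dots,x_n) : x_j=\phi_j(x_{i(j)}) \mbox{ for all } j \notin I\}.\]

\begin{thm}[See Theorem \ref{main}]\label{intro2}
Let $M_1,\dots,M_n$ be moduli spaces of bundles on non-isotrivial curves over $\ov{K}$. Let $Z \subset M_1 \times \dots \times M_n$ be an irreducible closed subvariety which maps onto every factor. If $Z$ has dense small points, then $Z$ is diagonal.
\end{thm}

Non-isotriviality is necessary. For constant curves all constant points have height zero, so every constant subvariety has dense small points. Both theorems also fail for Jacobians, as the graphs of an isogeny and of the addition map show. The closest statements known to us concern products of non-exceptional rational maps of $\mb{P}^1$ and are due to Medvedev and Scanlon \cite{MS} and to Ghioca, Nguyen and Ye \cite{GNY}.

The method of \cite{MN, BDK} does not apply here, since a rational map need not respect intermediate Jacobians. There is also no group law or endomorphism to work with. We proceed in two steps.

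The first step is to show that a subvariety with dense small points is tangent to the isomonodromy foliation (Theorem \ref{small}). This follows the pattern of the theorem of Cantat, Gao, Habegger and Xie on abelian schemes \cite[Theorem B]{CGHX}. We give a full proof for products and arbitrary degenerations. It uses Bost's slope method \cite{Bo1}, Berndtsson's positivity theorem \cite{Be}, and estimates for the degenerating metric on the moduli space.

The second step is the main point of the article, and concerns a single fiber. Hitchin \cite{Hi2} showed that the derivative of the complex structure along the leaves is given by a holomorphic tensor $\sigma \in H^0(M,S^2T_M)$. It is nonzero when the curve moves. (Lam and Litt \cite{LL} use the corresponding non-vanishing for moduli of connections.) Call a subvariety \emph{compatible} if its tangent spaces stay complex to first order (Definition \ref{compatible}). We prove:

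\begin{thm}[See Theorem \ref{rigid}]\label{intro3}
Let $M_1,\dots,M_n$ be moduli spaces of bundles on complex curves, and let $\sigma_i \in H^0(M_i,S^2T_{M_i})$ be nonzero. Then every compatible subvariety of $M_1 \times \dots \times M_n$ which maps onto each factor is diagonal.
\end{thm}

A compatible subvariety produces self-adjoint holomorphic endomorphisms of the image of $\sigma$. These are parallel, and so they give new global tensors on $M$. On the other hand, Bott's obstruction \cite{Bt} prevents a nonzero tensor from being tangent to a proper foliation or to a divisor. The first fact controls the dimension of the fibers of a correspondence, and the second rules out ramification and contraction.

We do not treat degrees which are not prime to the rank, and we do not classify the subvarieties which fail to dominate a factor.

The article is organized as follows. In \S\ref{sec2} we estimate the metrics near the degenerate fibers. In \S\ref{sec3} we study small points. In \S\ref{sec4} we prove the three theorems above. The known results that we use are stated in Appendix \ref{app}.

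\section{Degeneration of the metric on the relative moduli space}\label{sec2}

In this section we bound theta functions near the bad fibers, with an exponent that does not depend on the level (Theorem \ref{estimate}).

\begin{note}\label{notation}
Let $M=M_1 \times \dots \times M_n$ be a product of moduli spaces of bundles on curves over $K$, and let $m:=\dim M$. A finite extension of $K$ multiplies $\hh$ by a constant, and removing points from $B$ does not change it. So we may assume that $B$ is affine and hyperbolic, has trivial canonical bundle, and that all the curves are smooth over $B$.

Denote by $p:\mc{M} \to B$ the product of the relative moduli spaces. It carries the product foliation, the sum $\omega$ of the forms and the tensor product $\Theta$ of the Hermitian line bundles of Proposition \ref{family}. Thus $c_1(\Theta)=\omega$, and $K_{\mc{M}/B} \otimes \Theta=p^*\mc{A}$ for a line bundle $\mc{A}$ on $B$.

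Let $\eta$ be the hyperbolic area form of $B$, which has finite mass. Let $s_B$ be the number of punctures. Fix a smooth function $\ell \ge 1$ on $B$ which equals $-\log|t|^2$ near each puncture, where $t$ is a local coordinate. We normalize $dd^c$ so that $dd^c\log|t|^2$ is the Dirac mass. The letter $C$ denotes constants which do not depend on the level $k$ appearing below, while $C_k$ may depend on $k$.
\end{note}

\subsection{The canonical height}

\begin{lem}\label{flux}
Let $B' \to B$ be a finite cover of degree $e$. Let $v$ be a locally integrable function on $B'$ with $dd^cv=\nu_+-\nu$, where $\nu_+$ is a positive measure and $\nu$ is a finite signed measure. If $v \le a\ell+O(1)$ near the punctures, then
\[\nu_+(B') \le \nu(B')+a\,e\,s_B.\]
\end{lem}

\begin{proof}
Pushing forward, we may assume that $B'=B$. Let $\lambda(T)$ be the sum, over the punctures, of the mean of $v$ on the circle $\ell=T$. By Jensen's formula, $\lambda'(T)=(\nu_+-\nu)(\{\ell<T\})$ for almost all large $T$. This tends to $\nu_+(B)-\nu(B)$, whereas $\lambda(T) \le as_BT+O(1)$.
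\end{proof}

\begin{prop}\label{finite}
The height is finite. More precisely, for $n=1$ let $P$ be given by a bundle on the family of curves over a cover $B'$ of degree $e$. Extend it to a vector bundle $\mc{E}$ on a smooth projective surface. Then
\[0 \le \hh(P) \le c_2(\mc{E}nd\,\mc{E})/e.\]
Equality holds on the right if all fibers over the completion of $B'$ are smooth and $\mc{E}$ is stable on them.
\end{prop}

\begin{proof}
Let $h_0$ be a smooth metric on $\mc{E}$. Over $B'$, let $h$ be the fiberwise projectively flat metric with the same determinant. Let $v(b)$ be Donaldson's functional of the pair $(h_0,h)$ on the fiber over $b$. Since $h$ minimizes this functional, $v \le 0$. Since the functional is the fiber integral of a Bott--Chern form \cite[\S 1]{Do}, a positive multiple of $dd^cv$ equals
\[P^*\omega-\pi_*c_2(\mc{E}nd\,\mc{E},h_0),\]
where $\pi$ is the family of curves. Now apply Lemma \ref{flux}. In the last case of the statement we can take $h_0=h$.
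\end{proof}

\subsection{Growth of the Hodge metric}

Fix a puncture, and write $t=e^{2\pi i\tau}$ and $y=\mr{Im}\,\tau$. Over the upper half plane, the foliation identifies the fibers of $p$ with a fixed compact symplectic manifold $(R,\omega)$. Denote by $g_\tau$ the resulting K\"ahler metrics on $R$.

\begin{lem}\label{growth}
For $|\mr{Re}\,\tau| \le 1$ and $y \ge 1$ we have $(Cy)^{-1}g_i \le g_\tau \le Cy\,g_i$. The scalar curvature of $g_\tau$ is bounded in absolute value by $Cy^C$.
\end{lem}

\begin{proof}
We may assume that $n=1$. The classifying map to Teichm\"uller space is holomorphic, so it decreases distances \cite{Ro}. Hence the curve over $\tau$ is $Cy$-quasiconformal to the curve $\Sigma$ over $i$, compatibly with the markings. The conformal structure over $\tau$ therefore defines an inner product $\langle\,,\rangle_\tau$ on the $L^2$ one-forms of $\Sigma$, which is within a factor $Cy$ of the fixed one.

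The tangent space of $R$ at a flat connection $A$ is $H^1(\Sigma,\mr{ad}\,A)$, and $g_\tau$ is a constant multiple of the Hodge norm. Quasiconformal maps preserve $W^{1,2}$, so the Hodge norm of $[a]$ is the minimum of $\|a+d_Au\|_\tau$ over $u \in W^{1,2}$. This gives the first assertion.

Cover $R$ by finitely many relatively compact charts $x \mapsto A(x)$, given by smooth families of flat connections. On $W^{1,2}$ consider the forms
\[Q(u,u')=\langle d_Au,d_Au'\rangle_\tau, \qquad b_j(u)=\langle \partial_jA,d_Au\rangle_\tau .\]
Up to a constant, $g_\tau(\partial_j,\partial_l)=\langle\partial_jA,\partial_lA\rangle_\tau-Q^{-1}(b_j,b_l)$. The first term, $Q$ and $b_j$ are $O(y)$, and so are their derivatives in $x$. The connections are irreducible and $R$ is compact, so $Q^{-1}=O(y)$. Thus the first two derivatives of $g_\tau$ grow polynomially. So does $g_\tau^{-1}$, and the lemma follows.
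\end{proof}

All the metrics $g_\tau$ have the same volume form, and their Dirichlet forms are at least $(Cy)^{-1}$ times that of $g_i$. So their Sobolev and Poincar\'e constants are $O(y)$. Moser iteration (see \cite[Chapter 8]{GT}) then gives, on every fiber $\mc{M}_b$,
\begin{equation}\label{moser}
\mr{osc}\,u \le C\ell^C\sup|\Delta u|, \qquad \sup|s|^2 \le C_k\,\ell^C\int_{\mc{M}_b}|s|^2\omega^m .
\end{equation}
Here $u$ is a smooth function and $s \in H^0(\mc{M}_b,\Theta^k)$. The second inequality uses $\Delta|s|^2 \ge -Ck|s|^2$.

\subsection{The Ricci potential}

Give $K_{\mc{M}/B}$ the metric induced by $\omega$. For a local frame $\mathbf{e}$ of $\mc{A}$, let $F:=\log|p^*\mathbf{e}|^2$, the norm being that of $K_{\mc{M}/B} \otimes \Theta$. Let $\ov{F}$ be the fiberwise average of $F$ with respect to $\omega^m$. The formula $|\mathbf{e}|^2=\exp\ov{F}$ defines a metric on $\mc{A}$, whose curvature we denote by $\alpha$. The function $f:=F-\ov{F}$ does not depend on $\mathbf{e}$, so it is defined on all of $\mc{M}$.

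\begin{prop}\label{ricci}
We have $|\alpha| \le C\eta$ and $|f| \le C\ell$.
\end{prop}

\begin{proof}
Along a leaf, $\Theta$ is flat, and $K_{\mc{M}/B}$ is the determinant of the Hodge bundle of the real polarized variation of weight one $H^1(\mr{ad}\,A)$. Apply the Ahlfors--Schwarz lemma to its period map. It gives $|dd^cF| \le C\eta$ along every leaf, with $C$ depending only on $m$. The measure $\omega^m$ is invariant under the foliation. By averaging we get $|\alpha| \le C\eta$, and hence $|dd^cf| \le C\eta$ along the leaves.

On a fiber, $dd^cf$ is the difference of the Ricci form and $\omega$. By Lemma \ref{growth} and \eqref{moser}, $|f| \le C\ell^C$. It remains to make this bound linear.

Near a puncture, restrict $f$ to a leaf and regard it as a function on the half plane $y \ge 1$. Then $|f| \le Cy^C$ and $|\Delta f| \le Cy^{-2}$, uniformly in $\mr{Re}\,\tau$ and in the leaf. Solving Dirichlet problems on an exhaustion, with the barriers $\pm C\log y$, we find $w$ with $\Delta w=\Delta f$ and $|w| \le C\log y$.

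Subtract from $f-w$ the Poisson integral of its boundary values, which is bounded. The result is harmonic, vanishes on $y=1$ and grows polynomially. By reflection it is a harmonic polynomial. Since it is bounded on horizontal lines, it equals $c(y-1)$. Its value at $y=2$ bounds $c$ independently of the leaf. Therefore $|f| \le Cy$.
\end{proof}

\subsection{Theta functions}

For $k \ge 1$ let $W_k:=p_*\Theta^k$, with the metric
\[\|s\|^2:=\int_{\mc{M}_b}|s|^2e^f\omega^m .\]

\begin{thm}\label{estimate}
The Hermitian bundle $W_k \otimes \mc{A}$ is semi-positive. For $s \in (W_k)_b$ we have
\[\sup|s|^2 \le C_k\,e^{C\ell(b)}\,\|s\|^2,\]
where $C$ does not depend on $k$.
\end{thm}

\begin{proof}
We have $W_k \otimes \mc{A}=p_*(K_{\mc{M}/B} \otimes \Theta^{k+1})$. By the definition of $f$, its metric is a constant multiple of the natural $L^2$ metric. So Theorem \ref{berndtsson} gives the first assertion. The second follows from \eqref{moser} and Proposition \ref{ricci}.
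\end{proof}

\section{Small points and the isomonodromy foliation}\label{sec3}

In this section we translate the density of small points into a differential condition, and we show that small points exist. We keep the notation of \S\ref{sec2}.

\begin{thm}\label{small}
Let $Z \subset M$ be a geometrically integral closed subvariety of positive dimension, with closure $\mc{Z} \subset \mc{M}$. If $Z$ has dense small points, then the foliation is tangent to $\mc{Z}$ at every smooth point.
\end{thm}

\begin{proof}
For large $k$, the sheaf $Q_k:=p_*(\Theta^k|_{\mc{Z}})$ is a quotient bundle of $W_k$ with fibers $H^0(\mc{Z}_b,\Theta^k)$. Let $N=N_k$ be its rank, and give it the quotient metric. By Theorem \ref{estimate}, the form $\gamma_k:=c_1(Q_k \otimes \mc{A})$ is semi-positive.

\emph{Step 1.} We claim that
\begin{equation}\label{slope}
\int_B\gamma_k \le CN.
\end{equation}
Fix $\epsilon>0$. By density there are $P_1,\dots,P_N \in Z(\ov{K})$, of height less than $\epsilon$, which impose independent conditions on $H^0(Z,\Theta^k)$. They are defined over a cover $B'$, say of degree $e$. Let $\delta \neq 0$ be the determinant of the evaluation map $Q_k \to \bigoplus_j P_j^*\Theta^k$ on $B'$, and put $v=\log|\delta|^2$. Then
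\[dd^cv=[\mr{div}\,\delta]+\gamma_k-N\alpha-k\sum_jP_j^*\omega .\]
Theorem \ref{estimate} and Hadamard's inequality give $v \le CN\ell+O(1)$. By Lemma \ref{flux},
\[e\int_B\gamma_k \le eN\int_B\alpha+ekN\epsilon+eNCs_B .\]
Letting $\epsilon \to 0$ proves \eqref{slope}.

\emph{Step 2.} Suppose that the foliation is not tangent to $\mc{Z}$ at a smooth point $z$. Then $\omega$ is positive definite on $T_z\mc{Z}$. This is an open condition, so we may assume that the fibers of $\mc{Z}$ are integral over a small disc $U$ around $p(z)$.

Choose a smooth function $\chi \ge 0$ with $\chi(z)>0$ and with small compact support in $p^{-1}(U)$. Scale it so that $\omega/2+dd^c\chi$ is positive definite on $T\mc{Z}$ along $\mc{Z} \cap \mr{supp}\,\chi$. We construct a bounded smooth function $\psi$ on $p^{-1}(U)$ with
\[\psi|_{\mc{Z}}=\chi|_{\mc{Z}} \quad \mbox{and} \quad dd^c\psi \ge -\omega/2 .\]

Let $t_j$ be sections of some $\Theta^{k_0}$ which generate the ideal of $\mc{Z}$. Put $u=\sum|t_j|^2$ and $a=1/(4k_0)$. For any $L>0$, both $a\log u$ and $a\log(1+Lu)$ have $dd^c \ge -\omega/4$. At smooth points of $\mc{Z}$, the form $dd^cu$ is semi-positive with kernel $T\mc{Z}$. So for large $L$ the function $\psi_1=\chi+a\log(1+Lu)$ satisfies $dd^c\psi_1 \ge -\omega/2$ near $\mc{Z} \cap p^{-1}(\ov{U})$. Take for $\psi$ a regularized maximum of $\psi_1$ and $a\log u+L'$, with $L'$ large.

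\emph{Step 3.} Insert the weight $e^{-k\psi}$ in the metric of $W_k|_U$, and let $\|\cdot\|_\psi$ be the new quotient metric on $Q_k$. Put
\[E_k:=\frac{1}{kN}\log\frac{\det\|\cdot\|^2}{\det\|\cdot\|_\psi^2}.\]
Theorem \ref{berndtsson} still applies, so $\gamma_k/(kN)+dd^cE_k \ge 0$ on $U$. We have $|E_k| \le \sup|\psi|$. By Theorem \ref{volume}, the $E_k$ converge pointwise to a positive multiple of
\[E(b)=\sum_{j=0}^{\dim Z}\int_{\mc{Z}_b}\chi\,(\omega+dd^c\chi)^j\wedge\omega^{\dim Z-j}.\]
By \eqref{slope}, the mass of $\gamma_k/(kN)$ tends to zero. Hence $dd^cE \ge 0$. But $E$ has compact support in $U$ and is positive near $p(z)$. This is impossible, and the theorem follows.
\end{proof}

\begin{prop}\label{dense}
The variety $M$ has dense small points.
\end{prop}

\begin{proof}
Let $k$ be so large that $\Theta^k$ is relatively very ample, and put $N=\mr{rk}\,W_k$. We first find sections $s_1,\dots,s_N$ of $W_k$, holomorphic on $B$, which form a basis at some point $b_0$ and satisfy
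\begin{equation}\label{moderate}
\log|s_j|^2 \le C\ell+O(1) \quad \mbox{on } \mc{M}.
\end{equation}

Let $z$ be a closed algebraic embedding of $B$ in affine space. For suitable large constants, the function $\varphi=C_1(C_2\log(1+|z|^2)-\log\ell)$ is $O(\ell)$ and satisfies $dd^c\varphi \ge \alpha+\eta$. By Theorem \ref{estimate}, the bundle $W_k$ with the weight $e^{-\varphi}$ has curvature at least $\eta$. H\"ormander's theorem \cite[Chapter VIII]{De} gives holomorphic $W_k$-valued one-forms with prescribed values at $b_0$, which are square integrable for the weight $e^{-C\ell}$.

Divide them by a nowhere vanishing algebraic one-form. Using Proposition \ref{ricci}, we get sections $s_j$ for which the function $b \mapsto \int_{\mc{M}_b}|s_j|^2\omega^m$ is integrable against $e^{-C\ell}\eta$. This function is subharmonic, because $\Theta$ is flat along the leaves. By the mean value inequality it is $O(e^{C\ell})$. Now \eqref{moser} gives \eqref{moderate}.

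Next we check that the $s_j$ are algebraic up to a common meromorphic factor from $B$. For $P \in M(\ov{K})$, apply Lemma \ref{flux} to $\log\sum_j|s_j(P)|^2$. Since $\hh(P)$ is finite, the map $(s_1(P):\dots:s_N(P))$ from $B'$ to $\mb{P}^{N-1}$ has finite area. So it extends over the punctures and is algebraic. Thus the projective transformation from an algebraic basis of $W_k$ to $(s_j)$ sends algebraic points of $M$ to algebraic points. Using $N+1$ points in general position, we see that it is algebraic.

For an effective horizontal cycle $\mc{Y}$ of relative dimension $j$, put
\[h(\mc{Y})=\int_{\mc{Y}}\omega^{j+1}, \qquad d(\mc{Y})=\int_{\mc{Y}_b}\omega^j .\]
Suppose that $j \ge 1$ and $h(\mc{Y})<\infty$. Let $s$ be a general $\mb{C}$-linear combination of $s_1,\dots,s_N$, and let $\mc{Y}'$ be the horizontal part of $\mc{Y} \cdot \mr{div}\,s$. Apply the Poincar\'e--Lelong formula and Lemma \ref{flux} to $b \mapsto \int_{\mc{Y}_b}\log|s|^2\omega^j$. This gives
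\[h(\mc{Y}') \le k\,h(\mc{Y})+C\,d(\mc{Y}), \qquad d(\mc{Y}')=k\,d(\mc{Y}).\]
We have $h(\mc{M})=0$, since $\omega^{m+1}=0$. After $m$ steps we reach a zero-cycle on $M$ whose average height is at most $mC/k$. The sections are general, so this cycle avoids any given proper closed subset. Letting $k$ grow proves the proposition.
\end{proof}

\section{Rigidity of correspondences and the Torelli theorem}\label{sec4}

In this section we classify the compatible subvarieties of a product of moduli spaces (Theorem \ref{rigid}). We then combine this with \S\ref{sec3} to obtain the main results. Until \S\ref{last} the ground field is $\mb{C}$.

\begin{note}
Let $M$ be a single moduli space of bundles, with its K\"ahler form $\omega$. Denote by $\omega^\flat:\ov{T}_M \to T_M^*$ the map $\ov{v} \mapsto \omega(\,\cdot\,,\ov{v})$. We regard a nonzero tensor $\sigma \in H^0(M,S^2T_M)$ as a map $T_M^* \to T_M$, and put $\mu:=\sigma \circ \omega^\flat$.

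Let $\mc{F} \subset T_M$ be the saturation of the image of $\sigma$. It is a Hermitian sub-bundle over an open set $M^\circ$ whose complement has codimension at least two. Since $M$ is simply connected, so is $M^\circ$.
\end{note}

\begin{defi}\label{compatible}
Given $(M_i,\sigma_i)$ for $1 \le i \le n$, let $\mu=\bigoplus\mu_i$ on the product. An irreducible closed subvariety $Z$ of the product is \emph{compatible} if $\mu(\ov{T}_Z) \subset T_Z$ on a dense Zariski open subset of $Z$.
\end{defi}

Since $\mu$ is block diagonal, the image of a compatible subvariety in a partial product is compatible. So is every component of a general fiber of such a projection.

\subsection{The image of a symmetric tensor}

\begin{lem}\label{bott}
Let $\sigma \in H^0(M,S^2T_M)$ be nonzero.
\begin{enumerate}
\item If $x$ is a local equation of a prime divisor $D \subset M$, then $\sigma(dx)$ does not vanish identically on $D$.
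\item At a general point, the sections of $\mc{F}$ and their iterated brackets span $T_M$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $g_{ij}$ be the transition functions of a non-trivial line bundle. Its first Chern class is a nonzero multiple of $[\omega]$. Hence the cocycle $\sigma(d\log g_{ij})$ represents a nonzero multiple of $[\mu] \in H^1(M,T_M)$. By Theorem \ref{hitchin} it is not a coboundary. We show that it would be one if (1) or (2) failed.

Suppose that (1) fails, and let $x_i$ be local equations of $D$. The vector fields $\xi_i=\sigma(dx_i)/x_i$ are holomorphic, and $\xi_i-\xi_j=\sigma(d\log(x_i/x_j))$. This is a contradiction.

Suppose that (2) fails. Then $\mc{F}$ lies in a foliation of some codimension $q \ge 1$, which is regular outside a subset of codimension two. Let $\mc{N}^*$ be its conormal sheaf. Since $\sigma$ is symmetric, it annihilates $\mc{N}^*$. The line bundle $\det\mc{N}^* \subset \Omega^q_M$ is non-trivial, because $H^0(M,\Omega^q_M)=0$.

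Let $\theta_i$ be local generators of it, with $\theta_i=g_{ij}\theta_j$. Near a regular point of the foliation we have $d\theta_i=\beta_i \wedge \theta_i$, where $\beta_i$ is unique modulo $\mc{N}^*$. So $\xi_i=\sigma(\beta_i)$ is well defined, and it extends over the singular set by Hartogs' theorem. Again $\xi_i-\xi_j=\sigma(d\log g_{ij})$, a contradiction.
\end{proof}

\begin{lem}\label{descent}
Let $q:Y \to M^\circ$ be a smooth morphism, with $Y$ an irreducible variety. Let $A$ be a holomorphic self-adjoint endomorphism of $q^*\mc{F}$. Then the eigenvalues of $A$ are constant, and $A$ is the pull-back of a holomorphic endomorphism of $\mc{F}|_{M^\circ}$.
\end{lem}

\begin{proof}
Taking adjoints in $\db A=0$ shows that $A$ is parallel for the Chern connection. So its eigenvalues are constant, and it is locally constant on the fibers of $q$.

Shrink $Y$ so that $q$ is a topological fibration over a Zariski open set $U \subset M^\circ$. Then $A$ defines a multivalued parallel endomorphism of $\mc{F}|_U$. It has finitely many branches, which $\pi_1(U)$ permutes transitively.

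Consider small loops around a general point of a divisor in $M^\circ \setminus U$. The connection is smooth on $M^\circ$, so their holonomy tends to the identity as they shrink. The branches have constant norm, and distinct branches stay at a fixed positive distance from each other. Hence these loops fix every branch. They normally generate $\pi_1(U)$, so there is only one branch. It is bounded and holomorphic on $U$, and therefore extends to $M^\circ$.
\end{proof}

\subsection{Fibers of compatible subvarieties}

\begin{prop}\label{fibers}
Let $W$ be a product of moduli spaces of bundles with nonzero tensors, and let $Z \subset M \times W$ be a compatible subvariety which maps onto $M$. Then the general fiber of $Z$ over its image in $W$ is either finite or all of $M$.
\end{prop}

\begin{proof}
Choose a smooth dense open set $Y \subset Z$ on which the projection $q:Y \to M^\circ$ is smooth and the projection to $W$ has constant rank. Let $\mc{T}$ be the kernel of $T_Y \to T_W$. It is a holomorphic sub-bundle of both $T_Y$ and $q^*T_M$. Compatibility gives $\mu(\ov{\mc{T}}) \subset \mc{T}$.

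Now $\omega^\flat(\ov{\mc{T}})$ is the annihilator of the orthogonal complement $\mc{T}^\perp \subset q^*T_M$. So the mixed component of $\sigma$ vanishes, and
\[q^*\sigma=\sigma'+\sigma'' \quad \mbox{with } \sigma' \in S^2\mc{T} \mbox{ and } \sigma'' \in S^2\mc{T}^\perp .\]
The form $\db\sigma'$ has values in $S^2\mc{T}$. By the Leibniz rule, $\db\sigma''$ has values in $\mc{T}^\perp \cdot q^*T_M$. These sub-bundles of $S^2q^*T_M$ are complementary, and $\db\sigma=0$. Hence $\sigma'$ and $\sigma''$ are both holomorphic.

After shrinking $Y$, their images give an orthogonal holomorphic splitting of $q^*\mc{F}$. By Lemma \ref{descent}, the projector onto the second summand comes from $M^\circ$. Its composition with $\sigma$ is $\sigma''$. So $\sigma''$ is the pull-back of a global section of $S^2T_M$, which we also denote by $\sigma''$.

If $\sigma''=0$, then $\mc{F}$ is tangent to the general fiber, viewed as a subvariety of $M$. So are all brackets of its sections. Since $Z$ maps onto $M$, Lemma \ref{bott}(2) shows that the fiber is $M$.

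Suppose that $\sigma'' \neq 0$. Let $v$ be a local holomorphic section of $\mc{T} \subset T_Y$. The $(0,1)$-form $\beta=\iota_vq^*\omega$ is $\db$-closed. It vanishes on the conjugate of the holomorphic distribution $\mc{D}=(dq)^{-1}(\mr{Im}\,\sigma'')$. For holomorphic vector fields $u_1,u_2$ we have
\[0=\db\beta(\ov{u}_1,\ov{u}_2)=\ov{u}_1\beta(\ov{u}_2)-\ov{u}_2\beta(\ov{u}_1)-\beta(\ov{[u_1,u_2]}).\]
So $\beta$ also vanishes on the conjugates of all iterated brackets of $\mc{D}$. By Lemma \ref{bott}(2), applied to $\sigma''$, these brackets span $T_Y$ at a general point. Thus $\beta=0$, and $v=0$. Therefore $\mc{T}=0$ and the general fiber is finite.
\end{proof}

\subsection{Finite correspondences}

\begin{prop}\label{isogeny}
Let $Z \subset M \times M'$ be compatible with nonzero tensors $\sigma$ and $\sigma'$. Suppose that both projections are surjective and generically finite. Then $Z$ is the graph of an isomorphism.
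\end{prop}

\begin{proof}
\emph{Step 1.} Let $Y \subset Z$ be a dense open set which is \'etale over both factors, and on which both tensors have maximal rank. Identify the tangent bundles of $M$ and $M'$ with $T_Y$. Compatibility says that
\begin{equation}\label{same}
\sigma \circ \omega^\flat=\sigma' \circ \omega'^\flat .
\end{equation}
In particular $\sigma$ and $\sigma'$ have the same image $\mc{F}$. Each of them induces a symmetric isomorphism $\mc{F}^* \to \mc{F}$. Let $A=\sigma'\sigma^{-1}$, a holomorphic automorphism of $\mc{F}$. Its transpose is $\sigma^{-1}\sigma'$, so \eqref{same} gives
\[\omega(v,\ov{u})=\omega'(Av,\ov{u}) \quad \mbox{for } u,v \in \mc{F}.\]
Thus $A$ is positive and self-adjoint for both metrics. By Lemma \ref{descent}, it has constant eigenvalues and comes from $M^\circ$. Hence $\widehat{\sigma}=A\sigma$ is a nonzero element of $H^0(M,S^2T_M)$. For every local branch $\phi$ of the correspondence we obtain
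\begin{equation}\label{lipschitz}
\phi_*\widehat{\sigma}=\sigma' \quad \mbox{and} \quad c^{-1}|v| \le |d\phi(v)| \le c|v| \ \mbox{ for } v \in \mc{F},
\end{equation}
with one constant $c$.

\emph{Step 2.} Let $D \subset M$ be a prime divisor. Take coordinates $(x,y_1,y_2,\dots)$ at a general point $o \in D$, with $D=\{x=0\}$. Near $o$, a branch $\phi$ is a holomorphic function of $(x^{1/e},y)$ for some $e \ge 1$. We show that it is a holomorphic function of $(x,y)$.

Let $\mc{R}$ be the ring of pull-backs by $\phi$ of the holomorphic germs on $M'$ at $\phi(o)$. For $u \in \mc{R}$ put $\xi_u=\widehat{\sigma}(du)$. By \eqref{lipschitz}, this vector field is $\phi$-related to a holomorphic vector field on $M'$. So it preserves $\mc{R}$, and it is bounded.

Put $\zeta=\widehat{\sigma}(dx)$. By Lemma \ref{bott}(1), $\zeta(o) \neq 0$. For $u \in \mc{R}$ the function $\zeta(u)=\xi_u(x)$ is bounded, hence holomorphic in $(x^{1/e},y)$. By \eqref{lipschitz}, $|d\phi(\zeta)|$ is bounded below near $o$. Therefore
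\begin{equation}\label{unit}
\zeta(u_0)(o) \neq 0 \quad \mbox{for some } u_0 \in \mc{R}.
\end{equation}

Suppose that a non-integral power of $x$ occurs in the expansion of some element of $\mc{R}$. Let $\gamma$ be the smallest such exponent, and write $u_\gamma(y)$ for the coefficient of $x^\gamma$ in $u$. If $\gamma<1$ and $u_\gamma \neq 0$, then $\xi_u$ has the leading term $\gamma u_\gamma x^{\gamma-1}\zeta$, which is unbounded. So $\gamma>1$.

For $u,w \in \mc{R}$, the function $\widehat{\sigma}(du,dw)=\xi_u(w)$ lies in $\mc{R}$. By the minimality of $\gamma$, its coefficient of $x^{\gamma-1}$ is zero. A product of derivatives of two non-integral terms has order at least $2\gamma-2>\gamma-1$, so it does not contribute. We obtain
\[u_\gamma\,\zeta(w)|_D+w_\gamma\,\zeta(u)|_D=0 .\]
Taking $u=w=u_0$ and using \eqref{unit} gives $(u_0)_\gamma=0$. Taking only $u=u_0$ then gives $w_\gamma=0$ for all $w \in \mc{R}$. This contradicts the choice of $\gamma$, so $\phi$ is holomorphic at $o$.

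\emph{Step 3.} The vector field $\xi_{u_0}$ is now holomorphic, and it is transverse to $D$ by \eqref{unit}. It is $\phi$-related to a holomorphic vector field on $M'$, so its flow preserves the critical locus of $\phi$. If that locus contained $D$ near $o$, it would contain an open set. So $\phi$ is a local isomorphism at a general point of $D$.

By Step 2, the normalization of $M$ in $\mb{C}(Z)$ is unramified in codimension one. By purity it is \'etale, and $M$ is simply connected. Hence $Z \to M$ is birational, and by symmetry so is $Z \to M'$. We have just seen that neither the birational map $M \dashrightarrow M'$ nor its inverse contracts a divisor. So it identifies the anticanonical rings. As $M$ and $M'$ are Fano, it is an isomorphism.
\end{proof}

\begin{thm}\label{rigid}
Let $Z \subset M_1 \times \dots \times M_n$ be compatible with nonzero tensors $\sigma_1,\dots,\sigma_n$. If $Z$ maps onto every factor, then $Z$ is diagonal.
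\end{thm}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. The image of $Z$ in $M_2 \times \dots \times M_n$ is diagonal. After dropping the coordinates which are determined by others, we may assume that it is the whole product. We may also assume that $Z$ is not $M_1 \times \dots \times M_n$.

For $S \subset \{2,\dots,n\}$ let $M_S=\prod_{i \in S}M_i$, and let $Z_S$ be the image of $Z$ in $M_1 \times M_S$. Choose $S$ minimal with $Z_S \neq M_1 \times M_S$. It is not empty, since $Z$ maps onto $M_1$. By Proposition \ref{fibers}, the map $Z_S \to M_S$ is generically finite.

Pick $j \in S$ and put $T=S \setminus \{j\}$. Then $Z_S$ maps onto both $M_1 \times M_T$ and $M_j \times M_T$. Let $Y \subset M_1 \times M_j$ be a component of the general fiber of $Z_S \to M_T$. It is compatible, maps onto both factors, and is generically finite over $M_j$. In particular $Y \neq M_1 \times M_j$. Proposition \ref{fibers}, applied to the factor $M_j$, shows that $Y$ is also generically finite over $M_1$. By Proposition \ref{isogeny}, $Y$ is the graph of an isomorphism $M_j \to M_1$.

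There are only finitely many such isomorphisms (Theorem \ref{basic}), and $Z$ is irreducible. So one equation $x_1=\phi(x_j)$ holds on all of $Z$. Since $Z$ maps onto $M_2 \times \dots \times M_n$, this equation defines $Z$.
\end{proof}

\subsection{The main results}\label{last}

We return to the ground field $\ov{K}$.

\begin{thm}\label{main}
Let $M_1,\dots,M_n$ be moduli spaces of bundles on non-isotrivial curves. Let $Z \subset M_1 \times \dots \times M_n$ be an irreducible closed subvariety with dense small points, which maps onto every factor. Then $Z$ is diagonal.
\end{thm}

\begin{proof}
Extend $K$ so that everything is defined over it, and use Notation \ref{notation}. The schemes $\mr{Isom}_B(\mc{M}_i,\mc{M}_j)$ are of finite type, because isomorphisms preserve the anticanonical polarizations. They have finite fibers. After extending $K$ and shrinking $B$, each of them is a finite disjoint union of sections. So there are finitely many diagonal subvarieties over $\ov{K}$, and every diagonal subvariety of a fiber is the fiber of one of them.

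Let $b \in B$ be general. Then $\mc{Z}_b$ is integral and maps onto every factor. The Kodaira--Spencer class of each curve at $b$ is nonzero, so it defines a nonzero tensor $\sigma_i$ on $(\mc{M}_i)_b$ (Theorem \ref{hitchin}).

By Theorem \ref{small}, near a general point $z \in \mc{Z}_b$ the variety $\mc{Z}$ is a product in the trivialization given by the foliation. Hence the real subspace $T_z\mc{Z}_b$ is complex for the complex structures of all nearby fibers. Differentiating at $b$ and using Theorem \ref{hitchin}(2), we find that $\mc{Z}_b$ is compatible. By Theorem \ref{rigid} it is diagonal. Thus $\mc{Z}$ agrees with one fixed diagonal subvariety over infinitely many points $b$, and so $Z$ is diagonal.
\end{proof}

\begin{cor}\label{torelli}
Let $M$ and $M'$ be moduli spaces of bundles on non-isotrivial curves $X$ and $X'$. Let $\phi:M \dashrightarrow M'$ be a dominant rational map with $\hh \circ \phi \le c\,\hh$ on a dense open set. Then $\phi$ is an isomorphism, $X \cong X'$, and the two ranks are equal.
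\end{cor}

\begin{proof}
By Proposition \ref{dense}, the closure of the graph of $\phi$ has dense small points. It maps onto both factors and it is not $M \times M'$. By Theorem \ref{main} it is the graph of an isomorphism. The remaining assertions follow from Theorem \ref{basic}, applied over $\ov{K} \cong \mb{C}$.
\end{proof}

\appendix
\section{Moduli spaces of stable bundles in families}\label{app}

Here we collect the known results used above.

\begin{thm}\label{basic}
Let $M=M_X(r,\Lambda)$, where $X$ is a complex curve. Then $M$ is a Fano manifold with Picard group $\mb{Z}$ and finite automorphism group. The natural map $H^1(X,T_X) \to H^1(M,T_M)$ is bijective. The variety $M$ determines $X$ and $r$.
\end{thm}

\begin{proof}
See \cite{NR}, and also \cite{MN, Ty} for the last assertion.
\end{proof}

\begin{prop}\label{family}
Let $\pi:\mc{X} \to B$ be a smooth family of curves and let $p:\mc{M} \to B$ be a relative moduli space of bundles.
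\begin{enumerate}
\item Over a simply connected base, $\mc{M}$ is canonically diffeomorphic to $R \times B$. Here $R$ is the compact manifold of flat $PU(r)$-connections on a fixed projective bundle, modulo special unitary gauge transformations. The leaves $\{A\} \times B$ are holomorphic.
\item Give the universal endomorphism bundle $\mc{E}nd$ the metric coming from the fiberwise projectively flat metrics. Then $\omega:=\pi_*c_2(\mc{E}nd)$ is the pull-back of a positive multiple of the Atiyah--Bott form of $R$. It is a closed semi-positive $(1,1)$-form, whose kernel is the tangent bundle of the leaves. On a fiber it is the K\"ahler form of a multiple of the Hodge metric.
\item The line bundle $\Theta:=(\det R\pi_*\mc{E}nd)^{-1} \otimes (\det R\pi_*\mc{O})^{r^2}$, with its Quillen metric, has curvature $\omega$. The bundle $K_{\mc{M}/B} \otimes \Theta$ is pulled back from $B$.
\end{enumerate}
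\end{prop}

\begin{proof}
The identification in (1) is the theorem of \cite{NS}. A leaf is holomorphic because a flat connection on a fiber extends to a flat connection on the nearby total space. For (2) see \cite[\S 9]{AB}. The curvature vanishes along the curves, so only its mixed part contributes to $\pi_*c_2$, and this gives the cup product on $H^1(\mr{ad}\,A)$. The first assertion of (3) is the curvature formula of \cite{BGS}. The second holds because $T_{\mc{M}/B}$ is the first direct image of the trace-free part of $\mc{E}nd$.
\end{proof}

\begin{thm}\label{hitchin}
For $\kappa \in H^1(X,T_X)$, define $\sigma_\kappa \in H^0(M,S^2T_M)$ by $\sigma_\kappa(\Phi,\Psi)=\langle\kappa,\mr{tr}(\Phi\Psi)\rangle$, where $\Phi,\Psi \in T_E^*M=H^0(X,\mr{ad}\,E \otimes K_X)$.
\begin{enumerate}
\item The map $\kappa \mapsto \sigma_\kappa$ is an isomorphism onto $H^0(M,S^2T_M)$.
\item In a family with Kodaira--Spencer class $\kappa$, the first order variation of the subspace $T^{0,1} \subset TR \otimes \mb{C}$ is the map $\sigma_\kappa \circ \omega^\flat:T^{0,1} \to T^{1,0}$, up to a nonzero constant which we absorb in $\sigma_\kappa$.
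\item The map $H^0(M,S^2T_M) \to H^1(M,T_M)$, $\sigma \mapsto [\sigma \circ \omega^\flat]$, is injective.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is the quadratic part of the statement that all regular functions on $T^*M$ come from the Hitchin map; see \cite{Hi1, BNR, BL}. Part (2) is proved in \cite[\S 2]{Hi2}. By (2), the class $[\sigma_\kappa \circ \omega^\flat]$ is the Kodaira--Spencer class of the family of moduli spaces. So (3) follows from (1) and Theorem \ref{basic}.
\end{proof}

\begin{thm}[{\cite[Theorem 1.2]{Be}}]\label{berndtsson}
Let $p:\mc{Y} \to B$ be a proper holomorphic submersion with $\mc{Y}$ K\"ahler, and let $L$ be a semi-positive Hermitian line bundle on $\mc{Y}$. Then $p_*(K_{\mc{Y}/B} \otimes L)$, with its $L^2$ metric, is Nakano semi-positive.
\end{thm}

\begin{thm}\label{volume}
Let $L$ be a Hermitian line bundle with curvature $\omega>0$ on a projective manifold with a smooth volume form. Let $\psi$ be a smooth function with $\omega+dd^c\psi>0$, and let $Z$ be an integral subvariety of dimension $d$. For large $k$, give $H^0(Z,L^k)$ the quotients $\|\cdot\|$ and $\|\cdot\|_\psi$ of the ambient $L^2$ norms with weights $1$ and $e^{-k\psi}$. Then
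\[\lim_{k \to \infty}\frac{1}{k\,h^0(Z,L^k)}\log\frac{\det\|\cdot\|^2}{\det\|\cdot\|^2_\psi}
=\frac{1}{(d+1)(L^d \cdot Z)}\sum_{j=0}^d\int_Z\psi\,(\omega+dd^c\psi)^j\wedge\omega^{d-j}.\]
\end{thm}

\begin{proof}
For the supremum norms on $Z$ this is \cite[Theorem A]{BE}, which over $\mb{C}$ goes back to \cite{BB}. The quotient norms differ from the supremum norms by a factor $e^{o(k)}$. One inequality is the mean value inequality. The other is the theorem that sections on $Z$ extend with a loss of $e^{o(k)}$ in the supremum norm \cite[Theorem A.1]{Bo2}; see also \cite{Zh}.
\end{proof}

\end{document}
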